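\documentclass[10pt]{amsart}
\usepackage{a4}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\g}{\mathbb{G}}
\newcommand{\Comp}{\mathbb{C}}
\newcommand{\z}{\mathbb{Z}}
\newcommand{\Pol}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}
\title{Dixmier's Problem for Discrete Quantum Groups of Kac Type}
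\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dixmier asked whether a group must be amenable if all of its uniformly bounded Hilbert space representations are unitarizable. For discrete groups this was recently confirmed by OpenAI. On the quantum side, Brannan and Youn showed that every completely bounded representation of the convolution algebra of an amenable discrete quantum group of Kac type is similar to a $\ast$-representation. We prove the converse, with no additional hypothesis: every non-amenable discrete quantum group of Kac type has representations of completely bounded norm arbitrarily close to $1$ that are not similar to $\ast$-representations. The proof combines a boundary dichotomy with a monogamy theorem for commuting von Neumann algebras, obtained from quantum expanders.
\end{abstract}

\maketitle

\section{Introduction}

Day \cite{Da50} and Dixmier \cite{Di50} proved that the uniformly bounded Hilbert space representations of an amenable group are unitarizable, and Dixmier asked if any other group has this property. After many partial results, among them \cite{BoFe91, Pi98, EpMo09, MoOz10}, the discrete case was settled in 2026.

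\begin{theorem}[OpenAI \cite{OAI26}; see also \cite{Al26}]\label{thm:groups}
A discrete group is amenable if and only if each of its uniformly bounded Hilbert space representations is similar to a unitary representation.
\end{theorem}

For a locally compact quantum group $\g$, the role of uniformly bounded representations is played by the completely bounded representations of the convolution algebra $L^1(\g)$. The resulting similarity problem was studied in \cite{BrSa10, BrDaSa13, LeSaSp16, BrYo19}. We use the terminology of Brannan and Youn.

\begin{definition}[\cite{BrYo19}]
A locally compact quantum group $\g$ has the Day-Dixmier property if the completely contractive representations of $L^1(\g)$ on Hilbert spaces are $\ast$-representations, and the completely bounded ones are similar to $\ast$-representations.
\end{definition}

It was shown in \cite{BrYo19} that amenability does not imply this property outside the class of Kac algebras, and that it does imply it for discrete quantum groups of Kac type. In the latter class, which contains all discrete groups, one can therefore ask Dixmier's question.

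\begin{question}\label{Q}
Is a discrete quantum group of Kac type with the Day-Dixmier property necessarily amenable?
\end{question}

The closest earlier work is that of Khosravi and Youn \cite{KhYo26}. They ask for non-unitarizable representations of non-amenable discrete quantum groups, and they construct them for the free unitary and the non-amenable free orthogonal quantum groups by lifting representations from quotients. They also prove that non-degenerate completely contractive representations of any discrete quantum group are $\ast$-representations. Lifting from classical quotients, even with Theorem \ref{thm:groups} in hand, says nothing about quantum groups whose classical quotients are all amenable.

Our objective is to answer Question \ref{Q} in full.

\begin{theorem}\label{thm:main}
For a discrete quantum group $\g$ of Kac type, the following are equivalent.
\begin{enumerate}
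\item $\g$ is amenable.
\item $\g$ has the Day-Dixmier property.
\item For some $\epsilon>0$, every non-degenerate representation $\pi:L^1(\g)\to B(H_\pi)$ with $\|\pi\|_{cb}\le 1+\epsilon$ is similar to a $\ast$-representation.
\item For every non-degenerate $\ast$-representation $\sigma:L^1(\g)\to B(H_\sigma)$, every completely bounded $\sigma$-derivation $L^1(\g)\to B(H_\sigma)$ is inner.
\end{enumerate}
\end{theorem}

No exactness, finite generation or condition on the fusion rules is assumed. Theorem \ref{thm:groups} is a special case, and it is not used in the proof. We do not settle Dixmier's problem for non-discrete groups. For discrete quantum groups that are not of Kac type we obtain only a necessary condition (Corollary \ref{cor:nonKac}).

Let us describe the difficulty. The proof in \cite{OAI26} refines the Littlewood function method of \cite{BoFe91, EpMo09}. It splits a convolution operator into a part with sparse rows and a part with sparse columns. It then attaches matrix coefficients $P_i$ for which $\|\sum_iP_i\otimes f_i\|$ stays bounded whenever $(f_i)$ is a sparse family of indicator functions. Commutativity of $\ell^\infty(G)$ is used twice: to compare the splitting with its translates, and in the norm estimate. For non-commuting $f_i$ the estimate breaks down, because $f_i$ can imitate $\overline{P_i}$. This is a real concern for quantum groups, where $L^\infty(\g)$ may contain matrix blocks of unbounded size.

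We keep from \cite{OAI26} the idea of matrix coefficients and the use of the trace to bound the distance to a commutant. To avoid translates, we work on two copies of $L^2(\g)$ and compare a splitting on the first copy with a splitting on the second. This step is in the spirit of Pisier's simultaneous similarity problem \cite{Pi07}. For the norm estimate we distinguish two cases, according to the dimension of a commutative boundary algebra attached to the fusion rules.

If this algebra is finite dimensional, the splitting can be averaged so that the relevant operators approximately factor through a fixed matrix algebra, and random matrices do the rest. If it is infinite dimensional, we allow the estimate to fail. The row estimate and the column estimate involve two von Neumann algebras that commute with each other, and we construct coefficients for which the two estimates cannot fail together (Theorem \ref{thm:monogamy}). This is a form of monogamy of entanglement, and it is the main new ingredient. Quasicentral approximate units then select whichever estimate is valid.

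Section \ref{sec:prelim} contains the background material, and Section \ref{sec:criterion} reduces the problem to a finite system of inequalities. The monogamy theorem is proved in Section \ref{sec:monogamy}. Section \ref{sec:construction} treats the two cases above, and Section \ref{sec:end} concludes.

\section{Preliminaries}\label{sec:prelim}

Tensor products of C$^*$-algebras are minimal, and $\odot$ is the algebraic tensor product. We write $\tr$ for the normalized trace on $M_n$, and also for the partial trace $\tr\otimes\id$ on $M_n\otimes B(K)$. Tensor factors $1$ are omitted when no confusion can arise, and ``ucp'' means unital completely positive.

\subsection{Discrete quantum groups of Kac type}

A general reference is \cite{NeTu13}. From now on $\g$ is a discrete quantum group of Kac type. Let $\Pol=\mathrm{Pol}(\widehat\g)$ be the Hopf $\ast$-algebra of its compact dual, with comultiplication $\Delta$, antipode $S$ and Haar state $h$.

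By a {\it corepresentation} we mean a unitary $u\in M_n\otimes\Pol$ with $\Delta(u_{ij})=\sum_ku_{ik}\otimes u_{kj}$. Its character is $\chi_u=\sum_iu_{ii}$, and $u\otimes v$ stands for $u_{13}v_{23}$. Let $I=\mathrm{Irr}(\widehat\g)$, with representatives $u^\alpha$ of dimension $n_\alpha$. We often write $\alpha$ for $u^\alpha$.

The Kac condition says that $h$ is a trace, that $S$ is an involutive $\ast$-antiautomorphism, and that $\overline u=[u_{ij}^*]$ is unitary for every corepresentation $u$. The last fact gives
\begin{equation}\label{eq:kac}
\tr\big(u(x\otimes1)u^*\big)=\tr\big(u^*(x\otimes1)u\big)=\tr(x)1\qquad(x\in M_n).
\end{equation}
A self-intertwiner $X$ of $u\otimes v$ satisfies
\begin{equation}\label{eq:intertwiner}
v_{23}X_{12}v_{23}^*=u_{13}^*X_{12}u_{13}.
\end{equation}
By \eqref{eq:kac}, its two partial traces are therefore self-intertwiners of $u$ and of $v$.

Let $H$ be the GNS space of $h$. The algebra $\Pol$ acts on $H$ by left multiplication, with norm closure $A$. Right multiplication $\rho(x)\xi=\xi x$ is a $\ast$-antihomomorphism $\Pol\to A'$. For $X\in M_n\otimes B(H)$, let $X^{(1)}=X_{12}$ and $X^{(2)}=X_{13}$ in $M_n\otimes B(H)\otimes B(H)$. For a corepresentation $u$ we put
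\[\bu=(\id\otimes\Delta)(u)=u^{(1)}u^{(2)}.\]

\subsection{Completely bounded representations and derivations}

We regard an element $b=(b_\alpha)$ of $L^\infty(\g)=\prod_\alpha M_{n_\alpha}$ as the functional on $\Pol$ given by $b(u^\alpha_{ij})=(b_\alpha)_{ij}$, and we put $b_u=(\id\otimes b)(u)$. Our convention is that the comultiplication of $\g$ sends $b$ to $(b_{\alpha\otimes\beta})_{\alpha,\beta}$. The pairing then identifies $\Pol$ with a dense $\ast$-subalgebra of $L^1(\g)$. A linear map $\pi:\Pol\to B(K)$ extends to a completely bounded map on $L^1(\g)$ exactly when
\[\|\pi\|_{cb}=\sup_{\alpha\in I}\|(\id\otimes\pi)(u^\alpha)\|<\infty .\]
Non-degenerate representations correspond to unital homomorphisms on $\Pol$, and $\ast$-representations to $\ast$-homomorphisms; see \cite{BrDaSa13, KhYo26}. A {\it $\sigma$-derivation} is a linear map $D$ with $D(xy)=D(x)\sigma(y)+\sigma(x)D(y)$. It is {\it inner} if $D=[T,\sigma(\cdot)]$ for a bounded operator $T$.

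\subsection{Left and right convolution operators}

The orthonormal basis $(\sqrt{n_\alpha}\,u^\alpha_{ij})$ identifies $H$ with $\bigoplus_\alpha\Comp^{n_\alpha}\otimes\Comp^{n_\alpha}$. The operators $R(b)=(\id\otimes b)\Delta$ and $L(b)=(b\otimes\id)\Delta$, for $b\in L^\infty(\g)$, form the von Neumann algebras
\[\cR=\prod_\alpha 1\otimes M_{n_\alpha}\qquad\text{and}\qquad\cL=\prod_\alpha M_{n_\alpha}\otimes1=\cR'.\]
We identify $b$ with $R(b)$. Let $\cZ=\cR\cap\cL=\ell^\infty(I)$, with minimal projections $z_\alpha$. For $f\in\cZ$ we have $R(f)=L(f)$. Put $f[v]=\tr(f_v)$. This is the average of $f$ over the irreducible components of $v$, weighted by dimension. Every finitely supported probability measure on $I$ with rational weights arises in this way. Finally, define Markov operators on $\cZ$ by $(P_uf)(\beta)=f[u\otimes\beta]$.

\begin{lemma}\label{lem:LR}
Let $u\in M_n\otimes\Pol$ be a corepresentation.
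\begin{enumerate}
\item For $b\in\cR$, the operator $u^*(1\otimes b)u$ belongs to $M_n\otimes\cR$, and its $\beta$-block is $b_{u\otimes\beta}$.
\item $u(1\otimes\cL)u^*\subseteq M_n\otimes\cL$.
\item For $f\in\cZ$ we have $\tr(u^*fu)=P_uf$ and $\tr(ufu^*)=P_{\overline u}f$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in\Pol$, in Sweedler notation,
\begin{align*}
\sum_ku_{ki}^*R(b)(u_{kj}x)&=\sum_{k,l}u_{ki}^*u_{kl}x_{(1)}\,b(u_{lj}x_{(2)})=x_{(1)}\,b(u_{ij}x_{(2)}),\\
\sum_ku_{ik}L(b)(u_{jk}^*x)&=\sum_{k,l}b(u_{jl}^*x_{(1)})\,u_{ik}u_{lk}^*x_{(2)}=b(u_{ji}^*x_{(1)})\,x_{(2)}.
\end{align*}
This proves (1) and (2). It also shows that the operators in (3) are $R(f(\chi_u\,\cdot)/n)$ and $L(f(\chi_{\overline u}\,\cdot)/n)$. The $\beta$-block of $f(\chi_u\,\cdot)/n$ is a partial trace of the intertwiner $f_{u\otimes\beta}$. By Schur's lemma it is the scalar $f[u\otimes\beta]$. The same applies to $\overline u$.
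\end{proof}

\subsection{Amenability}

The quantum group $\g$ is amenable if and only if $\widehat\g$ is co-amenable \cite{Ru96, To06}. By the Kesten criterion of Skandalis (see \cite{Ba99} and \cite[Theorem 4.4]{Ky08}), this happens if and only if $\dim v$ lies in the spectrum of $\mathrm{Re}\,\chi_v\in A$ for every corepresentation $v$.

\begin{lemma}\label{lem:kesten}
Suppose that $\g$ is not amenable, and let $\epsilon>0$. There are a corepresentation $u\cong\overline u$, of dimension a power of $2$, and a function $\kappa:I\to(0,\infty)$ such that $P_u\kappa\le\epsilon\kappa$.
\end{lemma}

\begin{proof}
Let $v$ violate the Kesten condition. The character of $1\oplus v\oplus\overline v$ is self-adjoint, and its norm is less than $1+2\dim v$. Take many copies of a high tensor power, and add trivial corepresentations to reach a dimension $n=2^q$. This gives $u\cong\overline u$ with $\|\chi_u\|<\epsilon n$.

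By Frobenius reciprocity, the isometry $f\mapsto\sum_\alpha f(\alpha)n_\alpha\chi_\alpha$ from $\ell^2(I,n_\alpha^2)$ to $H$ intertwines $P_u$ with $\chi_u/n$. So $P_u$ is a self-adjoint operator of norm less than $\epsilon$ on this space. On each connected component of the locally finite graph of $P_u$, choose a point $\alpha$ and put $\kappa=\sum_{k\ge0}\epsilon^{-k}P_u^kz_\alpha$.
\end{proof}

\subsection{Some matrix estimates}\label{sub:matrix}

We will use Haagerup's Cauchy--Schwarz inequality \cite[Chapter 7]{Pi03}:
\begin{equation}\label{eq:CS}
\Big\|\sum_sa_s\otimes b_s\Big\|^2\le\Big\|\sum_sa_s\otimes\overline{a_s}\Big\|\,\Big\|\sum_sb_s\otimes\overline{b_s}\Big\|.
\end{equation}
We also need the quantum expanders of Hastings \cite{Has07}, in the form given by Pisier \cite{Pi14}. There is a constant $c_0\ge1$ such that, for all $m$ and $L$, some unitaries $v_1,\dots,v_L\in M_m$ satisfy
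\begin{equation}\label{eq:expander}
\Big\|\frac1L\sum_{s=1}^Lv_s\otimes\overline{v_s}-\Pi\Big\|\le\frac{c_0}{\sqrt L}.
\end{equation}
Here $\Pi$ is the projection onto the line spanned by $\sum_ie_i\otimes\overline{e_i}$.

Let $n=2^q$, $r=2q$ and $T=\z_2^r$. Tensor products of Pauli matrices give unitaries $W_t\in M_n$, $t\in T$, with $|T|^{-1}\sum_tW_t^*xW_t=\tr(x)1$. Given $N$, let $\Lambda=\Lambda_1*\dots*\Lambda_N$ be the free product of $N$ copies of $\z_2^r$, and let $\lambda$ be its regular representation. Denote the minimal projections of $\Comp[\Lambda_a]$ by $p_{a,t}$, $t\in T$. The next estimate is standard.

\begin{lemma}\label{lem:free}
Let $G_{a,t}$ be positive contractions on a Hilbert space, with $|T|^{-1}\sum_tG_{a,t}\le1/N$ for each $a\le N$. Then $\|\sum_{a,t}\lambda(p_{a,t})\otimes G_{a,t}\|\le4$.
\end{lemma}

\begin{proof}
Put $G_a=\sum_t\lambda(p_{a,t})\otimes G_{a,t}$, so that $0\le G_a\le1$. Let $Q_a$ project onto the reduced words that begin in $\Lambda_a$. Since $(1-Q_a)\lambda(p_{a,t})(1-Q_a)=|T|^{-1}(1-Q_a)$, we have $\|G_a^{1/2}\xi\|\le\|Q_a\xi\|+N^{-1/2}\|\xi\|$. The $Q_a$ are mutually orthogonal, so $\sum_a\|G_a^{1/2}\xi\|^2\le4\|\xi\|^2$.
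\end{proof}

With $N$ fixed, call $F\in M_n\otimes B(K)$ {\it thin} if $0\le F\le1$ and $\tr(F)\le1/N$.

\begin{lemma}\label{lem:strong}
Let $\mathcal F$ be a finite set of thin elements of $M_n\otimes M_l$. There are $m$ and unitaries $C_1,\dots,C_N\in M_m\otimes M_n$ such that $\|\sum_aC_a^*FC_a\|\le5$ for all $F\in\mathcal F$.
\end{lemma}

\begin{proof}
Take a partition of $1\in M_m$ into $|T|$ projections of equal rank. Conjugating it by $N$ independent Haar unitaries gives partitions $(p^m_{a,t})_t$. By the strong asymptotic freeness theorem of Collins and Male \cite{CoMa14}, almost surely the norm of every polynomial in the $p^m_{a,t}$ converges, as $m\to\infty$, to the norm of the same polynomial in the $\lambda(p_{a,t})$. This remains true for matrix coefficients, since injective $\ast$-homomorphisms are completely isometric. Put $C_a=\sum_tp^m_{a,t}\otimes W_t$ and apply Lemma \ref{lem:free} to $G_{a,t}=W_t^*FW_t$.
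\end{proof}

\section{A criterion for the failure of the Day-Dixmier property}\label{sec:criterion}

Let $\xi_0=1\otimes1\in H\otimes H$. For any $d$, let $\omega$ be the state $\tr\otimes\omega_{\xi_0,\xi_0}$ on $M_d\otimes B(H\otimes H)$.

\begin{definition}\label{def:splitting}
Let $\eta>0$. An $\eta$-splitting consists of integers $N,d\ge1$, unitaries $x_a\in M_d\otimes\Delta(\Pol)$, and operators
\[y_a\in M_d\otimes B(H)\otimes A,\qquad y_a'\in M_d\otimes A\otimes B(H)\qquad(1\le a\le N),\]
such that
\begin{enumerate}
\item[(a)] $\big|\sum_a\omega(x_a^*y_a-y_ax_a^*)\big|\ge N/2$, and
\item[(b)] $\big\|\sum_a\varepsilon_a(y_a-y_a')\big\|\le\eta\sqrt N$ for all signs $\varepsilon_a=\pm1$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:criterion}
Suppose that $\eta$-splittings exist for all $\eta>0$. Then there are a non-degenerate $\ast$-representation $\sigma$ of $L^1(\g)$ and a completely bounded $\sigma$-derivation that is not inner.
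\end{proposition}

\begin{proof}
Fix an $\eta$-splitting, and consider the unital $\ast$-representation $\sigma_\eta(x)=1_d\otimes(\rho\otimes\rho)(\Delta(Sx))$ of $\Pol$. For a choice of signs, put
\[X=\sum_a\varepsilon_ax_a,\qquad Y=\sum_a\varepsilon_ay_a,\qquad Y'=\sum_a\varepsilon_ay_a'.\]
Let $u$ be a corepresentation, and let $v$ be the unitary $(\id\otimes\rho S)(u)$. Then $(\id\otimes\sigma_\eta)(u)=v^{(2)}v^{(1)}$. The entries of $v$ commute with $A$. Hence $Y$ commutes with the entries of $v^{(2)}$, and $Y'$ with those of $v^{(1)}$. It follows that
\begin{equation}\label{eq:upper}
\big\|[1\otimes Y,(\id\otimes\sigma_\eta)(u)]\big\|=\big\|[1\otimes(Y-Y'),v^{(1)}]\big\|\le2\eta\sqrt N .
\end{equation}

Next we bound the distance from $Y$ to $\sigma_\eta(\Pol)'$ from below. If $Z\in B(H\otimes H)$ commutes with right multiplication by $\Delta(\Pol)$, then for $x\in\Delta(\Pol)$,
\[\langle Zx\xi_0,\xi_0\rangle=\langle(\rho\otimes\rho)(x)Z\xi_0,\xi_0\rangle=\langle Z\xi_0,x^*\xi_0\rangle=\langle xZ\xi_0,\xi_0\rangle .\]
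Thus $\omega(X^*Z-ZX^*)=0$ for all $Z\in\sigma_\eta(\Pol)'$. Since $\omega(X^*X)=\omega(XX^*)$, we get
\[|\omega(X^*Y-YX^*)|\le2\,\omega(X^*X)^{1/2}\,\mathrm{dist}(Y,\sigma_\eta(\Pol)').\]
Average over the signs. By (a), the left side has mean at least $N/2$, while $\omega(X^*X)$ has mean $N$. So $\mathrm{dist}(Y,\sigma_\eta(\Pol)')\ge\sqrt N/4$ for some choice of signs. For this choice put $Y_\eta=Y/(2\eta\sqrt N)$.

Let $\eta$ run through a sequence tending to $0$, and put $\sigma=\bigoplus_\eta\sigma_\eta$ and $D(x)=\bigoplus_\eta[Y_\eta,\sigma_\eta(x)]$. By \eqref{eq:upper}, $D$ is a $\sigma$-derivation with $\|D\|_{cb}\le1$. Suppose that $D=[T,\sigma(\cdot)]$. The diagonal blocks of $T$ then satisfy $Y_\eta-T_\eta\in\sigma_\eta(\Pol)'$. This forces $\|T\|\ge1/(8\eta)$ for all $\eta$, which is impossible.
\end{proof}

\section{A monogamy theorem}\label{sec:monogamy}

The unitaries in Lemma \ref{lem:strong} depend on the size of the coefficient algebra $M_l$. We now prove a substitute that allows infinite dimensional coefficients. No quantum groups appear in this section. We fix $N$ and $n=2^q$ and keep the notation of Subsection \ref{sub:matrix}. It will be essential that the resulting bounds do not depend on $n$.

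\subsection{Two families of unitaries}\label{sub:CD}

Fix an integer $k\ge1$. Everything constructed here depends on $k$, except $B_{r+1}=M_2^{\otimes r}\otimes M_n$ and the index sets
\[\Omega_j=\{1,\dots,N\}\times\{0,1\}^{j-1}\qquad(1\le j\le r+1).\]
We choose matrix algebras $B_r,B_{r-1},\dots,B_1$, in this order. Suppose that $B_{>j}=B_{j+1}\otimes\dots\otimes B_{r+1}\cong M_{d_j}$ has been chosen. Pick an integer $\ell_j\ge1$ with
\begin{equation}\label{eq:scale}
d_j^2\,2^{-\ell_j}\le1/k .
\end{equation}
Since $\Lambda$ is residually finite, it has a finite quotient in which no non-trivial reduced word of length at most $\ell_j$ becomes trivial. Let $B_j$ be the algebra of all operators on the $\ell^2$-space of this quotient, and let $p^j_{a,t}\in B_j$ be the image of $p_{a,t}$. Choose also unitaries $v^j_s\in B_j$, $s\in\Omega_j$, satisfying \eqref{eq:expander} with $L=|\Omega_j|$.

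Put $B_{\le j}=B_1\otimes\dots\otimes B_j$ and $B=B_{\le r+1}$. Let $e^j$ be the matrix unit $e_{12}$ in the $j$-th copy of $M_2$ in $B_{r+1}$. Then $c^j_s=v^j_se^j+(v^j_se^j)^*$ is a self-adjoint unitary, with spectral projections $q^j_s(i)=\frac12(1+(-1)^ic^j_s)$, $i=0,1$. Projections with different $j$ commute, and all of them commute with $M_n$. We can therefore define unitaries in $B$ by
\begin{align*}
C_a&=\sum_{i_1,\dots,i_r\in\{0,1\}}q^1_a(i_1)\,q^2_{(a,i_1)}(i_2)\cdots q^r_{(a,i_1,\dots,i_{r-1})}(i_r)\,W_{(i_1,\dots,i_r)},\\
D_a&=\sum_{t_1,\dots,t_r\in T}p^1_{a,t_1}\cdots p^r_{a,t_r}\,W_{t_1+\dots+t_r}.
\end{align*}

Both unitaries apply a Pauli matrix chosen by measurements on $B_1,\dots,B_r$. The unitary $C_a$ takes one bit from each factor, so it needs all the factors to be slightly random. The unitary $D_a$ needs only one factor to be very random. The first construction is modelled on block-source randomness extraction \cite{NiZu96} and on the use of quantum expanders as extractors \cite{BST10, BFSS14}. In the second, the use of finite quotients of a free product together with a moment estimate is as in \cite[Section 3]{Al26}.

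\subsection{Statement and proof}

Let $\cP\subseteq B(K)$ be a von Neumann algebra that is a direct product of type I factors. Let $\mathcal U\subseteq B(K)$ be a self-adjoint set, each element of which is an entry of a unitary $u\in M_l\otimes B(K)$, for some $l$, with
\begin{equation}\label{eq:normalize}
u(1\otimes\cP')u^*\subseteq M_l\otimes\cP' .
\end{equation}
We now let $k$ vary, and work in the C$^*$-algebra
\[\mathfrak Q=\prod_k\big(B\otimes B(K)\big)\Big/\bigoplus_k\big(B\otimes B(K)\big)\]
of bounded sequences modulo null sequences. Let $\fC\subseteq\mathfrak Q$ be the C$^*$-algebra generated by $\cP\cup\cP'\cup\mathcal U$ and by the bounded sequences with values in a single factor $B_j$, $1\le j\le r+1$. It contains $C_a$ and $D_a$.

\begin{theorem}\label{thm:monogamy}
Let $F_1,\dots,F_N\in M_n\otimes\cP$ and $G_1,\dots,G_N\in M_n\otimes\cP'$ be thin. Put $\theta=8\sqrt{c_0}\,N^{-1/4}$ and
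\[f=\Big(\sum_aC_a^*F_aC_a-\theta N\Big)_+,\qquad g=\Big(\sum_aD_a^*G_aD_a-8\Big)_+ .\]
Then $f\,\fC\,g=0$.
\end{theorem}

\begin{proof}
Let $J$ be the closed ideal of $\fC$ generated by $g$. In Steps 1--3 we fix $j\le r$ and write $E$ for the normalized partial trace over $B_j$. Call a bounded sequence $(b_k)$ {\it small} if there are positive operators $Q_k\in B_{\le j}\otimes\cP'$ with
\[b_kb_k^*\le Q_k\qquad\text{and}\qquad\|E(Q_k)\|\to0 .\]

{\it Step 1: the sequence $g$ is small.} We can write
\[Y:=\sum_aD_a^*G_aD_a=\sum_{a,t}p^j_{a,t}G_{a,t},\]
where, with $t'=\sum_{i\ne j}t_i$,
\[G_{a,t}=\sum_{(t_i)_{i\ne j}}\Big(\prod_{i\ne j}p^i_{a,t_i}\Big)W_{t+t'}^*G_aW_{t+t'}.\]
The $G_{a,t}$ are positive contractions commuting with $B_j$, and their average over $t$ is $\tr(G_a)\le1/N$. Put $\ell=\ell_j$. The trace of a product of $\ell$ of the projections $p^j_{a,t}$ equals the canonical trace of the corresponding product in $\Comp[\Lambda]$. So $E(Y^\ell)$ can be computed in the regular representation of $\Lambda$, and Lemma \ref{lem:free} gives $\|E(Y^\ell)\|\le4^\ell$. As $0\le Y\le N$, we have $g^2\le N^28^{-\ell}Y^\ell$, whence $\|E(g^2)\|\le N^22^{-\ell}$.

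Let $E'$ be the normalized partial trace over $B_{>j}$. It is an average of $d_j^2$ unitary conjugations, one of which is the identity. Hence $g^2\le Q:=d_j^2E'(g^2)\in B_{\le j}\otimes\cP'$. By \eqref{eq:scale}, $\|E(Q)\|\le N^2/k$.

{\it Step 2: small sequences represent a dense subset of $J$.} The small sequences form a right ideal, because $(b+b')(b+b')^*\le2bb^*+2b'b'^*$. It remains to show that they are stable under left multiplication by the generators of $\fC$. Let $bb^*\le Q$ as above.

A unitary $x$ in $B_{>j}$ or in $\cP$ commutes with $Q$. For a unitary $x$ in $\cP'$, or in some $B_i$ with $i\le j$, we have $xQx^*\in B_{\le j}\otimes\cP'$ and $\|E(xQx^*)\|=\|E(Q)\|$. So $xb$ is small in both cases, and we can take linear combinations of such $x$. Finally, if $u$ satisfies \eqref{eq:normalize}, then
\[u_{ii'}Qu_{ii'}^*\le\big(u(1\otimes Q)u^*\big)_{ii}\in B_{\le j}\otimes\cP' .\]
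Applying $E$ to the right side gives $(u(1\otimes E(Q))u^*)_{ii}$, which has norm at most $\|E(Q)\|$. So $u_{ii'}b$ is small.

{\it Step 3: an expander estimate on $J$.} Let $(w_s)_{s\in\Omega_j}$ be sequences of contractions in $B_{>j}\otimes\cP$, and put $X=|\Omega_j|^{-1}\sum_sv^j_sw_s$. We claim that
\begin{equation}\label{eq:step3}
\|b^*Xb\|\le\sqrt{c_0}\,|\Omega_j|^{-1/4}\|b\|^2\qquad(b\in J).
\end{equation}
By Step 2 we may assume that $b$ is small. Let $p_k\in B_{\le j}\otimes\cP'$ be the spectral projection of $Q_k$ for the interval $(\|E(Q_k)\|^{1/2}+1/k,\infty)$. Then $\|(1-p_k)b_k\|\to0$ and $\|E(p_k)\|\to0$. So it suffices to estimate
\[pXp=|\Omega_j|^{-1}\sum_s(pv^j_sp)\,w_s .\]
The operators $pv^j_sp$ lie in a product of type I factors, and the $w_s$ lie in its commutant. The norm of the sum is therefore at most its minimal tensor norm. By \eqref{eq:CS} and \eqref{eq:expander},
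\[\|pXp\|^2\le\Big\|\frac1{|\Omega_j|}\sum_spv^j_sp\otimes\overline{pv^j_sp}\Big\|\le\frac{c_0}{\sqrt{|\Omega_j|}}+\|(p\otimes\overline p)\Pi(p\otimes\overline p)\| ,\]
where $\Pi\in B_j\otimes\overline{B_j}$. The last term equals $\|\Pi(p\otimes\overline p)\Pi\|$, which is at most $\|\Pi(p\otimes1)\Pi\|=\|E(p)\|$. It tends to $0$, and \eqref{eq:step3} follows.

{\it Step 4: conclusion.} For $s=(a,t)\in\Omega_{r+1}$ put $Z_s=W_t^*F_aW_t$. For $s\in\Omega_j$, with $j=r,\dots,1$, put
\[Z_s=q^j_s(0)Z_{(s,0)}+q^j_s(1)Z_{(s,1)} .\]
By induction, $Z_{(s,0)}$ and $Z_{(s,1)}$ are positive contractions in $B_{>j}\otimes\cP$ that commute with $e^1,\dots,e^j$. For $a\in\Omega_1$ we obtain $Z_a=C_a^*F_aC_a$. Let $M_j$ be the average of $Z_s$ over $s\in\Omega_j$. Then $0\le M_{r+1}\le1/N$, and
\[M_j-M_{j+1}=\frac1{|\Omega_j|}\sum_{s\in\Omega_j}c^j_s\,\frac{Z_{(s,0)}-Z_{(s,1)}}2=\frac{X+X^*}2 ,\]
where $X$ is as in Step 3 with $w_s=e^j(Z_{(s,0)}-Z_{(s,1)})$. Since $|\Omega_j|=2^{j-1}N$, every contraction $b\in J$ satisfies
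\[\|b^*M_1b\|\le\frac1N+\sqrt{c_0}\,N^{-1/4}\sum_{j\ge1}2^{-(j-1)/4}\le\theta .\]
Thus the image of $\sum_aC_a^*F_aC_a=NM_1$ in the multiplier algebra of $J$ has norm at most $\theta N$. The image of $f$ is then zero, that is, $fJ=0$.
\end{proof}

\section{Discrete quantum groups without the Day-Dixmier property}\label{sec:construction}

\subsection{A boundary dichotomy}

For a corepresentation $v$, define a normal ucp $A$-bimodule map on $B(H)$ by
\[\Theta_v(X)=\frac1{\dim v}\sum_{i,j}\rho(v_{ij})^*X\rho(v_{ij}).\]
We have $\Theta_v\Theta_{v'}=\Theta_{v\otimes v'}$, and the maps $\Theta_v$ are exactly the rational convex combinations of the $\Theta_\alpha$, $\alpha\in I$. Since $\overline v$ is unitary,
\[\sum_{i,j}R(b)(xv_{ij})\,v_{ij}^*=\sum_{i,j,l}x_{(1)}v_{il}v_{ij}^*\,b(x_{(2)}v_{lj})=x_{(1)}\,b(x_{(2)}\chi_v).\]
So $\Theta_v$ preserves $\cR$ and $\cZ$, and
\begin{equation}\label{eq:theta}
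(\Theta_vb)_\beta=(\id\otimes\tr)(b_{\beta\otimes v}),\qquad(\Theta_vf)(\beta)=f[\beta\otimes v]\qquad(b\in\cR,\ f\in\cZ).
\end{equation}

Let $\cS$ be the point-weak$^*$ closure of the set of all $\Theta_v$. It is a compact convex set of ucp $A$-bimodule maps preserving $\cR$ and $\cZ$. It is also a semigroup, because each $\Theta_v$ is normal and $\Phi\mapsto\Phi\Psi$ is continuous. The following argument is the usual construction of Furstenberg--Hamana boundaries; compare \cite{KKSV22, HHN22}.

\begin{lemma}\label{lem:idempotent}
There is $\Theta\in\cS$ such that $\Theta\Phi\Theta=\Theta$ for all $\Phi\in\cS$. In particular, $\Theta^2=\Theta$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be minimal among the non-empty closed convex left ideals of $\cS$. For $\Psi\in\mathcal K$, the set $\{\Theta\in\mathcal K:\Theta\Psi=\Theta\}$ is non-empty by the Markov--Kakutani theorem. It is a closed convex left ideal, so it equals $\mathcal K$. Now take any $\Theta\in\mathcal K$ and put $\Psi=\Phi\Theta$.
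\end{proof}

We fix such a $\Theta$. By \cite{ChEf77}, $\cB=\Theta(\cR)$ is a C$^*$-algebra for the product $b\circ c=\Theta(bc)$, with the norm and matrix order inherited from $\cR$. It contains the commutative C$^*$-subalgebra $\cZ_\partial=\Theta(\cZ)$. We distinguish whether $\cZ_\partial$ has finite or infinite dimension.

\begin{remark}
Both cases occur among non-amenable quantum groups. For a discrete group, $\cZ_\partial$ is the algebra of continuous functions on the Furstenberg boundary. If the fusion rules are commutative, as for the free orthogonal quantum groups, then $\Theta_v\Theta=\Theta\Theta_v\Theta=\Theta$, and so $\cZ_\partial=\Comp$.
\end{remark}

\subsection{Case 1: $\cZ_\partial$ is infinite dimensional}

We begin with an averaging property of Powers type, in the spirit of \cite{Ha16}.

\begin{lemma}\label{lem:powers}
Suppose that $\dim\cZ_\partial=\infty$, and let $N\ge1$. There are $n=2^q$, corepresentations $u_a\cong\overline{u_a}$ of dimension $n$, and mutually orthogonal projections $e_a\in\cZ$ such that $P_{u_a}(1-e_a)\le1/N$ for $1\le a\le N$.
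\end{lemma}

\begin{proof}
Choose positive elements $f_1,\dots,f_N\in\cZ_\partial$ of norm $1$ with $\sum_af_a\le1$, and put $\epsilon=1/(4N)$. Fix $a$, and pick $\beta\in I$ with $f_a(\beta)>1-\epsilon$.

Let $\Theta_{v_i}\to\Theta$. By \eqref{eq:theta} and Lemma \ref{lem:idempotent}, the continuous affine functions $\Phi\mapsto(\Phi f_a)[\beta\otimes v_i]$ on $\cS$ converge pointwise to the constant $(\Theta\Phi f_a)(\beta)=f_a(\beta)$. They converge weakly in $C(\cS)$, since probability measures on $\cS$ have barycenters. By Mazur's theorem, some rational convex combination of them exceeds $1-\epsilon$ everywhere. In other words, there is a corepresentation $v$ with $(\Phi f_a)[v]>1-\epsilon$ for all $\Phi\in\cS$.

Taking $\Phi=\Theta_{\overline v\otimes\gamma}$, $\gamma\in I$, we get $P_{v\otimes\overline v}f_a\ge1-\epsilon$. Let $u_a$ consist of as many copies of $v\otimes\overline v$ as fit into dimension $n$, completed by trivial corepresentations. For large $n=2^q$ we have $P_{u_a}f_a\ge1-2\epsilon$ for every $a$. Let $e_a$ be the indicator function of $\{f_a>1/2\}$. These projections are orthogonal, and $1-e_a\le2(1-f_a)$.
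\end{proof}

\begin{proposition}\label{prop:case1}
If $\dim\cZ_\partial=\infty$, then $\eta$-splittings exist for all $\eta>0$.
\end{proposition}

\begin{proof}
Choose $N$ so large that, with $\theta$ as in Theorem \ref{thm:monogamy},
\begin{equation}\label{eq:N}
\theta N+10<N/2\qquad\text{and}\qquad5\sqrt{\theta N}+7<\eta\sqrt N .
\end{equation}
Take $n,u_a,e_a$ from Lemma \ref{lem:powers}, and $C_a,D_a$ from Subsection \ref{sub:CD}. We work in $\mathfrak Q$ with $K=H\otimes H$.

{\it Step 1: applying monogamy.} Consider the von Neumann algebras
\[\cP_1=\cR\,\overline\otimes\,B(H)\ \supseteq\ \cP_2=1\otimes\cR,\qquad\cP_1'=\cL\otimes1,\qquad\cP_2'=B(H)\,\overline\otimes\,\cL .\]
By Lemma \ref{lem:LR}(2), both $\cP_1$ and $\cP_2$ satisfy \eqref{eq:normalize} for $u^{(1)}$ and $u^{(2)}$, whenever $u$ is a corepresentation. Let $\mathcal U$ be the set of entries of all these unitaries. It is self-adjoint, since $\overline u$ is again a corepresentation.

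For $i=1,2$, define projections
\[F^i_a=\bu_a^*(1-e_a^{(i)})\bu_a,\qquad G^i_a=\bu_a(1-e_a^{(i)})\bu_a^* .\]
Omitting the index $a$, and putting $F=u^*(1-e)u$ and $G=u(1-e)u^*$, we have
\[F^1=u^{(2)*}F^{(1)}u^{(2)},\quad F^2=F^{(2)},\quad G^1=G^{(1)},\quad G^2=u^{(1)}G^{(2)}u^{(1)*}.\]
By Lemma \ref{lem:LR} and \eqref{eq:kac}, these projections are thin, with $F^i_a\in M_n\otimes\cP_i$ and $G^i_a\in M_n\otimes\cP_i'$. Put
\begin{gather*}
x_a=D_a^*\bu_aC_a,\qquad\widetilde F^i_a=C_a^*F^i_aC_a,\qquad\widetilde G^i_a=D_a^*G^i_aD_a,\\
f_i=\Big(\sum_a\widetilde F^i_a-\theta N\Big)_+,\qquad g_i=\Big(\sum_a\widetilde G^i_a-8\Big)_+ .
\end{gather*}
Let $\fC_i$ be the C$^*$-algebra generated by $M_n$ and all $C_a,D_a,u_a^{(i)},e_a^{(i)}$, and let $\fC_{12}=C^*(\fC_1,\fC_2)$. Three applications of Theorem \ref{thm:monogamy} give
\begin{equation}\label{eq:orth}
f_1\fC_{12}\,g_1=f_2\fC_{12}\,g_1=f_2\fC_{12}\,g_2=0 .
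\end{equation}

{\it Step 2: a central partition of unity.} Note that $g_1\in\fC_1$ and $f_2\in\fC_2$. By \cite{Ar77}, the ideal of $\fC_1$ generated by $g_1$ has a sequential approximate unit that asymptotically commutes with $\fC_1$. It commutes exactly with the $e_a^{(2)}$ and with the entries of the $u_a^{(2)}$. So it defines a positive contraction $\Psi_1\in\ell^\infty(\fC_{12})/c_0(\fC_{12})$ that commutes with $\fC_{12}$. Define $\Psi_2$ in the same way from the ideal of $\fC_2$ generated by $f_2$.

We have $(1-\Psi_1)g_1=(1-\Psi_2)f_2=0$. By \eqref{eq:orth}, $\Psi_1\Psi_2=0$, so that $\Psi_0=1-\Psi_1-\Psi_2$ is a positive contraction. Moreover,
\[\Psi_1f_1=\Psi_1f_2=0,\qquad\Psi_2g_1=\Psi_2g_2=0,\qquad\Psi_0f_2=\Psi_0g_1=0 .\]
Consequently, for $i=1,2$,
\begin{equation}\label{eq:sectors}
\begin{aligned}
\Big\|\Psi_1\sum_a\widetilde F^i_a\Big\|&\le\theta N,&\qquad\Big\|\Psi_2\sum_a\widetilde G^i_a\Big\|&\le8,\\
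\Big\|\Psi_0\sum_a\widetilde F^2_a\Big\|&\le\theta N,&\qquad\Big\|(1-\Psi_1)\sum_a\widetilde G^1_a\Big\|&\le8 .
\end{aligned}
\end{equation}

{\it Step 3: the splitting.} Define
\begin{align*}
y_a&=\Psi_1\,e_a^{(1)}x_a+(1-\Psi_1)\,x_a(1-e_a^{(1)}),\\
y_a'&=(1-\Psi_2)\,e_a^{(2)}x_a+\Psi_2\,x_a(1-e_a^{(2)}).
\end{align*}
The projections $e_a^{(i)}$ commute with $C_a$ and $D_a$. So $\widetilde F^i_a=x_a^*(1-e_a^{(i)})x_a$ and $\widetilde G^i_a=x_a(1-e_a^{(i)})x_a^*$, and hence
\[1-x_a^*y_a=\Psi_1\widetilde F^1_a+(1-\Psi_1)e_a^{(1)},\qquad y_ax_a^*=\Psi_1e_a^{(1)}+(1-\Psi_1)\widetilde G^1_a .\]
Since $\sum_ae_a\le1$, \eqref{eq:sectors} and \eqref{eq:N} give
\begin{equation}\label{eq:a}
\Big\|N-\sum_a(x_a^*y_a-y_ax_a^*)\Big\|\le\theta N+10<N/2 .
\end{equation}

Omitting the index $a$ again, we have $y-y'=\Psi_0w_0+\Psi_1w_1+\Psi_2w_2$, where
\begin{align*}
w_0&=x(1-e^{(1)})-e^{(2)}x=\widetilde G^1x\widetilde F^2-e^{(2)}xe^{(1)},\\
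w_1&=(e^{(1)}-e^{(2)})x=e^{(1)}x\widetilde F^2-e^{(2)}x\widetilde F^1,\\
w_2&=x(e^{(2)}-e^{(1)})=\widetilde G^1xe^{(2)}-\widetilde G^2xe^{(1)} .
\end{align*}
The last two lines use that $e^{(1)}$ and $e^{(2)}$ commute. The first line follows from
\[(1-e^{(2)})\bu(1-e^{(1)})=u^{(1)}(1-e^{(1)})(1-e^{(2)})u^{(2)}=G^1\bu F^2 .\]
For projections $P_a,P_a'\in\fC_{12}$, signs $\varepsilon_a$, and $\Psi\in\{\Psi_0,\Psi_1,\Psi_2\}$, factorization through a row and a column gives
\[\Big\|\Psi\sum_a\varepsilon_aP_ax_aP_a'\Big\|\le\Big\|\Psi\sum_aP_a\Big\|^{1/2}\Big\|\Psi\sum_aP_a'\Big\|^{1/2}.\]
Apply this to the six terms above, using \eqref{eq:sectors} and $\Psi_0\le1-\Psi_1$. We obtain
\begin{equation}\label{eq:b}
\Big\|\sum_a\varepsilon_a(y_a-y_a')\Big\|\le\sqrt{8\theta N}+1+2\sqrt{\theta N}+2\sqrt8<\eta\sqrt N .
\end{equation}

The finitely many strict inequalities \eqref{eq:a} and \eqref{eq:b} persist when $\Psi_1$ and $\Psi_2$ are replaced by sufficiently late terms of the approximate units. These terms lie in $\fC_1$ and $\fC_2$. They are therefore represented by sequences in $B\otimes B(H)\otimes1$ and $B\otimes1\otimes B(H)$, respectively. Evaluating at a sufficiently large index $k$ gives
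\[x_a\in B\otimes\Delta(\Pol),\qquad y_a\in B\otimes B(H)\otimes A,\qquad y_a'\in B\otimes A\otimes B(H)\]
that satisfy the same strict inequalities. They form an $\eta$-splitting.
\end{proof}

\subsection{Case 2: $\cZ_\partial$ is finite dimensional}

Let $U=\bigoplus_\alpha u^\alpha\in\cR\,\overline\otimes\,B(H)$, and let $\delta(b)=U(b\otimes1)U^*$ be the adjoint action of $\widehat\g$ on $\cR$. Its fixed point algebra is $\cZ$. The space
\[\cR_0=\{b\in\cR:\delta(b)\in\cR\odot\Pol\}\]
is a unital $\ast$-algebra and a right $\Pol$-comodule under $\delta$. In particular, it is spanned by the entries of {\it rows of type $v$}, for irreducible $v$. By this we mean tuples $(b_j)$ with $\delta(b_j)=\sum_ib_i\otimes v_{ij}$.

Let $b\in\cR_0$, with $\delta(b)=\sum_kb^k\otimes x_k$. Then $v(b_v\otimes1)v^*=\sum_kb^k_v\otimes x_k$ for every corepresentation $v$. Apply this to $v\otimes\beta$ and use Lemma \ref{lem:LR}(1). We find that $\id\otimes\delta$ maps $v^*bv$ to $v_{13}^*(\sum_kv^*b^kv\otimes x_k)v_{13}$. Hence
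\begin{equation}\label{eq:YD}
v^*(1\otimes\cR_0)v\subseteq M_{\dim v}\otimes\cR_0 .
\end{equation}
Applying it instead to $\beta\otimes v$, and using \eqref{eq:kac} and \eqref{eq:theta}, we find $\delta(\Theta_vb)=\sum_k\Theta_v(b^k)\otimes x_k$. Passing to the limit gives
\begin{equation}\label{eq:equivariant}
\Theta(\cR_0)\subseteq\cR_0,\qquad\delta\Theta=(\Theta\otimes\id)\delta\quad\text{on }\cR_0 .
\end{equation}

Let $\mathcal D\subseteq\cR\otimes B(H)$ be the closed span of $\{\delta(b)(1\otimes c):b,c\in\cR_0\}$. For a row $(b_j)$ of type $v$ and $c\in\cR_0$,
\[(1\otimes c)\delta(b_j)=\sum_l\delta(b_l)\big(1\otimes(v^*cv)_{lj}\big).\]
By \eqref{eq:YD}, $\mathcal D$ is therefore a unital C$^*$-algebra.

\begin{lemma}\label{lem:nuclear}
Suppose that $\dim\cZ_\partial<\infty$. Then the restriction of $\Theta\otimes\Theta$ to $\mathcal D$ is a point-norm limit of maps $\psi\phi$, where $\phi$ is a ucp map into a finite dimensional C$^*$-algebra and $\psi$ is completely positive with $\|\psi\|\le2$.
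\end{lemma}

\begin{proof}
{\it Step 1: a faithful trace.} Let $b^\natural=(\tr\,b_\alpha)_\alpha$ be the center-valued trace of $\cR$. By \eqref{eq:theta} it commutes with $\Theta$. For a finitely supported probability measure $\mu$ on $I$, put $\tau_\mu(b)=\mu(b^\natural)$. Choose such a measure $\mu_0$ whose support separates the elements of $\cZ_\partial$, and put $\tau(b)=\mu_0(\Theta(b^\natural))$.

Then $\tau$ is a tracial state on $\cR$, and it is the weak$^*$ limit of a net of states $\tau_\mu$. We have $\tau\Theta=\tau$, and so $\tau(b\circ c)=\tau(bc)$. If $b\in\cB$ is positive and $\tau(b)=0$, then $b^\natural\in\cZ_\partial$ vanishes on the support of $\mu_0$, so that $b=0$. Thus $\tau$ is a faithful trace on $\cB$.

By \eqref{eq:kac}, each $\tau_\mu$, and hence $\tau$, is $\delta$-invariant on $\cR_0$. The Schur orthogonality relations then show that distinct isotypic components of $\cR_0$ are orthogonal for all of these states.

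{\it Step 2: finite multiplicities.} By \eqref{eq:equivariant}, $\cB_0=\Theta(\cR_0)$ is a $\ast$-subalgebra of $\cB$ and a subcomodule of $\cR_0$. We claim that its isotypic components are finite dimensional. Let $v$ be irreducible of dimension $d$, and let $\mathcal M$ be the space of rows of type $v$ with entries in $\cB_0$. For $b,c\in\mathcal M$, the element $\sum_jb_jc_j^*$ is fixed by $\delta$. So $b\circ c^*:=\sum_jb_j\circ c_j^*$ belongs to $\cZ_\partial$.

Let $z$ be a minimal projection of $\cZ_\partial$. On $z\circ\mathcal M\subseteq\mathcal M$, the formula $b\circ c^*=\langle b,c\rangle z$ defines an inner product. Any $m$ orthonormal rows form a matrix $V\in M_{m,d}(\cB)$ with $V\circ V^*=1_m\otimes z$. Then $V^*\circ V\le1_d$, and taking traces gives $m\,\tau(z)\le d$. As there are only finitely many $z$, the claim follows.

{\it Step 3: approximating $\Theta$.} Let $\cR_\mu=\bigoplus_{\mu(\alpha)>0}M_{n_\alpha}\subseteq\cR_0$. Let $\phi_\mu:\cR\to\cR_\mu$ be $\Theta$ followed by restriction to these blocks. By Steps 1 and 2, there is a unique linear map $\psi_\mu:\cR_\mu\to\cB_0$ with
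\[\tau(c\,\psi_\mu(x))=\tau_\mu(cx)\qquad(c\in\cB_0,\ x\in\cR_\mu),\]
and it respects isotypic components. For $x_k\in\cR_\mu$ and $c_k\in\cB_0$,
\[\sum_{k,l}\tau\big(c_k^*\circ\psi_\mu(x_k^*x_l)\circ c_l\big)=\sum_{k,l}\tau_\mu\big((c_l\circ c_k^*)x_k^*x_l\big)=\tau_\mu\Big(\sum_{k,l}x_l\,\Theta(c_lc_k^*)\,x_k^*\Big)\ge0 .\]
The GNS representation of the closure of $\cB_0$ associated with $\tau$ is faithful, so $\psi_\mu$ is completely positive.

Now let $\tau_\mu\to\tau$, and fix $b\in\cR_0$. The elements $\psi_\mu\phi_\mu(b)$ stay in a fixed finite dimensional subspace of $\cB_0$, and
\[\tau(c\,\psi_\mu\phi_\mu(b))=\tau_\mu(c\,\Theta(b))\longrightarrow\tau(c\,\Theta(b))\qquad(c\in\cB_0).\]
Hence $\psi_\mu\phi_\mu(b)\to\Theta(b)$ in norm. Taking $b=1$ shows that $\|\psi_\mu\|\to1$.

{\it Step 4: approximating $\Theta\otimes\Theta$.} Consider finitely many elements $X=\delta(b)(1\otimes c)$ with $b,c\in\cR_0$. They lie in $\cR_0\odot B(H)$. So we can fix $\mu$ such that $(\psi_\mu\phi_\mu\otimes\Theta)(X)$ is close to $(\Theta\otimes\Theta)(X)$ and $\|\psi_\mu\|\le\sqrt2$.

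Put $v=\bigoplus_{\mu(\alpha)>0}u^\alpha\in\cR_\mu\otimes\Pol$, and define a ucp map on $\mathcal D$ by $\phi'(X)=v^*(\phi_\mu\otimes\id)(X)v$. By \eqref{eq:equivariant} and \eqref{eq:YD},
\[\phi'\big(\delta(b)(1\otimes c)\big)=(\phi_\mu(b)\otimes1)\,v^*(1\otimes c)v\in\cR_\mu\otimes\cR_0 .\]
Since $\Theta$ is an $A$-bimodule map,
\[(\psi_\mu\phi_\mu\otimes\Theta)(X)=(\psi_\mu\otimes\id)\big(v\,(\id\otimes\Theta)(\phi'(X))\,v^*\big).\]
By Step 3, on the right side we can replace $\Theta$ by some $\psi_\nu\phi_\nu$ with $\|\psi_\nu\|\le\sqrt2$, at the cost of a small error. The resulting map factors through $\cR_\mu\otimes\cR_\nu$, as required.
\end{proof}

\begin{proposition}\label{prop:case2}
If $\g$ is not amenable and $\dim\cZ_\partial<\infty$, then $\eta$-splittings exist for all $\eta>0$.
\end{proposition}

\begin{proof}
Choose $N$ with $\eta\sqrt N\ge11$, and put $\epsilon=1/(4N^2)$. Take $u\in M_n\otimes\Pol$ and $\kappa$ from Lemma \ref{lem:kesten}, and define
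\[y=\sum_{\kappa(\gamma)<\kappa(\beta)}z_\gamma\,u\,z_\beta,\qquad F=u^*y,\qquad G=yu^* .\]
By Lemma \ref{lem:LR}, $F$ is a projection in $M_n\otimes\cR$. Its $\beta$-block projects onto the components $\gamma$ of $u\otimes\beta$ with $\kappa(\gamma)<\kappa(\beta)$. In particular the sum converges strongly, and $G=uFu^*$ is a projection. By Lemma \ref{lem:LR}(3) and Markov's inequality, $\tr(1-F)$ and $\tr(G)$ belong to $\cZ$ and satisfy
\begin{equation}\label{eq:sparse}
\tr(1-F)(\beta)=(P_u1_{\{\kappa\ge\kappa(\beta)\}})(\beta)\le\epsilon,\qquad\tr(G)(\gamma)=(P_u1_{\{\kappa>\kappa(\gamma)\}})(\gamma)\le\epsilon .
\end{equation}

Consider
\[w=y^{(1)}u^{(2)}-u^{(1)}y^{(2)}=\bu\,\big(u^{(2)*}F^{(1)}u^{(2)}-F^{(2)}\big)=\big(G^{(1)}-u^{(1)}G^{(2)}u^{(1)*}\big)\,\bu .\]
By \eqref{eq:kac} and \eqref{eq:sparse}, each of $|w|$ and $|w^*|$ has the form $|P-P'|$, where $P$ and $P'$ are projections with partial traces at most $\epsilon$. Since $(P-P')^2\le2P+2P'$, Kadison's inequality gives $\tr|P-P'|\le2\sqrt\epsilon=1/N$. So $|w|$ and $|w^*|$ are thin.

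The blocks of $F$ are intertwiners. By \eqref{eq:intertwiner}, $(\id\otimes\delta)(F)=u^{(2)*}F^{(1)}u^{(2)}$. Thus the entries of $F$ lie in $\cR_0$, and $|w|\in M_n\otimes\mathcal D$. Write $\widetilde\Theta=\id\otimes\Theta\otimes\Theta$. Lemma \ref{lem:nuclear} provides a thin matrix $F_0=(\id\otimes\phi)(|w|)$ and a completely positive map $\psi$ with
\[\|\psi\|\le2,\qquad\|\widetilde\Theta(|w|)-(\id\otimes\psi)(F_0)\|\le1/N .\]

The same holds for $|w^*|$, with a thin matrix $G_0$. To see this, equip $\Pol$ with the opposite comultiplication, whose corepresentations are the adjoints $v^*$. This exchanges $\cR$ and $\cL$, and it leaves $H$, $\cZ$ and the set of maps $\Theta_v$ unchanged. So we may keep the same $\Theta$. Up to the flip of $H\otimes H$, the operator $-w^*$ is built from $u^*$ and $y^*=\sum z_\beta u^*z_\gamma$ exactly as $w$ is built from $u$ and $y$. The preceding paragraph therefore applies to it.

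Choose unitaries $C_a$ by applying Lemma \ref{lem:strong} to $F_0$ and $G_0$. Then both $\sum_aC_a^*\widetilde\Theta(|w|)C_a$ and $\sum_aC_a^*\widetilde\Theta(|w^*|)C_a$ have norm at most $2\cdot5+1=11$. The matrix
\[\begin{pmatrix}|w^*|&\varepsilon_aw\\ \varepsilon_aw^*&|w|\end{pmatrix}\]
is positive. Applying $\widetilde\Theta$, conjugating by $C_a$ and summing over $a$, we get
\[\Big\|\sum_a\varepsilon_aC_a^*\widetilde\Theta(w)C_a\Big\|\le11\le\eta\sqrt N .\]

Put $\widetilde y=(\id\otimes\Theta)(y)$ and
\[x_a=C_a^*\bu C_a,\qquad y_a=C_a^*\,\widetilde y^{(1)}u^{(2)}C_a,\qquad y_a'=C_a^*\,u^{(1)}\widetilde y^{(2)}C_a .\]
Since $\Theta$ fixes $A$, we have $y_a-y_a'=C_a^*\widetilde\Theta(w)C_a$. This proves condition (b) of Definition \ref{def:splitting}. By bimodularity, $u^*\widetilde y=(\id\otimes\Theta)(F)$ and $\widetilde yu^*=(\id\otimes\Theta)(G)$. Then \eqref{eq:kac} and \eqref{eq:sparse} give $\omega(x_a^*y_a)\ge1-\epsilon$ and $\omega(y_ax_a^*)\le\epsilon$. As $\epsilon\le1/4$, condition (a) holds as well.
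\end{proof}

\section{Proof of the main theorem and consequences}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The implication (1)$\Rightarrow$(2) is the theorem of Brannan and Youn \cite[Section 4.1 and Appendix A]{BrYo19}, and (2)$\Rightarrow$(3) is clear.

For (3)$\Rightarrow$(4) we use the classical triangular construction. Let $D$ be a $\sigma$-derivation with $\|D\|_{cb}\le\epsilon$. Then
\[\pi=\begin{pmatrix}\sigma&D\\0&\sigma\end{pmatrix}\]
is a non-degenerate representation with $\|\pi\|_{cb}\le1+\epsilon$. If it is similar to a $\ast$-representation, the invariant subspace $H_\sigma\oplus0$ has a closed invariant complement. This complement has the form $\{(T\xi,\xi):\xi\in H_\sigma\}$ for a bounded operator $T$, and its invariance means that $D=[T,\sigma(\cdot)]$. By scaling, every completely bounded $\sigma$-derivation is inner.

Finally, suppose that $\g$ is not amenable. By Propositions \ref{prop:case1} and \ref{prop:case2}, $\eta$-splittings exist for all $\eta>0$. By Proposition \ref{prop:criterion}, (4) fails.
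\end{proof}

Recall that $L^1(\g)$ has the {\it completely bounded similarity property} if each completely bounded representation is similar to a completely contractive one. In that case it has a finite similarity degree $d_{cb}(L^1(\g))$ \cite{Pi98, BrYo19}. The main theorem excludes all finite degrees above $2$.

\begin{corollary}
Let $\g$ be a discrete quantum group of Kac type. Then $L^1(\g)$ has the completely bounded similarity property if and only if $\g$ is amenable, and in that case $d_{cb}(L^1(\g))\le2$.
\end{corollary}

\begin{proof}
Non-degenerate completely contractive representations of $L^1(\g)$ are $\ast$-representations \cite{KhYo26}. So the similarity property implies condition (3) of Theorem \ref{thm:main}. The converse, with the bound on the degree, is in \cite[Appendix A]{BrYo19}.
\end{proof}

Combined with the lifting principle of \cite{KhYo26}, the theorem also gives information beyond the Kac case.

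\begin{corollary}\label{cor:nonKac}
Let $\g$ be any discrete quantum group with the Day-Dixmier property. Then every closed quantum subgroup $\mathbb K$ of $\widehat\g$ that is of Kac type is co-amenable.
\end{corollary}

\begin{proof}
The restriction map $\mathrm{Pol}(\widehat\g)\to\mathrm{Pol}(\mathbb K)$ is a surjective $\ast$-homomorphism that sends corepresentations to corepresentations. Composing with it turns a completely bounded representation $\pi$ of $L^1(\widehat{\mathbb K})$ into one of $L^1(\g)$. Any similarity that makes the latter a $\ast$-representation does the same for $\pi$. By Theorem \ref{thm:main}, $\widehat{\mathbb K}$ is amenable.
\end{proof}

\begin{thebibliography}{BrDaSa13}

\bibitem[Al26]{Al26} V. Alekseev, {\it A geometric account of the solution to the Dixmier unitarisability problem}, arXiv:2612.48798.

\bibitem[Ar77]{Ar77} W. Arveson, {\it Notes on extensions of C$^*$-algebras}, Duke Math. J. 44 (1977), 329--355.

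\bibitem[Ba99]{Ba99} T. Banica, {\it Representations of compact quantum groups and subfactors}, J. Reine Angew. Math. 509 (1999), 167--198.

\bibitem[BST10]{BST10} A. Ben-Aroya, O. Schwartz and A. Ta-Shma, {\it Quantum expanders: motivation and construction}, Theory Comput. 6 (2010), 47--79.

\bibitem[BFSS14]{BFSS14} M. Berta, O. Fawzi, V. B. Scholz and O. Szehr, {\it Variations on classical and quantum extractors}, arXiv:1402.3279.

\bibitem[BoFe91]{BoFe91} M. Bo\.zejko and G. Fendler, {\it Herz-Schur multipliers and uniformly bounded representations of discrete groups}, Arch. Math. 57 (1991), 290--298.

\bibitem[BrDaSa13]{BrDaSa13} M. Brannan, M. Daws and E. Samei, {\it Completely bounded representations of convolution algebras of locally compact quantum groups}, M\"unster J. Math. 6 (2013), 445--482.

\bibitem[BrSa10]{BrSa10} M. Brannan and E. Samei, {\it The similarity problem for Fourier algebras and corepresentations of group von Neumann algebras}, J. Funct. Anal. 259 (2010), 2073--2097.

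\bibitem[BrYo19]{BrYo19} M. Brannan and S.-G. Youn, {\it On the similarity problem for locally compact quantum groups}, J. Funct. Anal. 276 (2019); arXiv:1709.08032.

\bibitem[ChEf77]{ChEf77} M.-D. Choi and E. G. Effros, {\it Injectivity and operator spaces}, J. Funct. Anal. 24 (1977), 156--209.

\bibitem[CoMa14]{CoMa14} B. Collins and C. Male, {\it The strong asymptotic freeness of Haar and deterministic matrices}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014), 147--163.

\bibitem[Da50]{Da50} M. M. Day, {\it Means for the bounded functions and ergodicity of the bounded representations of semi-groups}, Trans. Amer. Math. Soc. 69 (1950), 276--291.

\bibitem[Di50]{Di50} J. Dixmier, {\it Les moyennes invariantes dans les semi-groupes et leurs applications}, Acta Sci. Math. (Szeged) 12 (1950), 213--227.

\bibitem[EpMo09]{EpMo09} I. Epstein and N. Monod, {\it Nonunitarizable representations and random forests}, Int. Math. Res. Not. (2009), 4336--4353.

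\bibitem[Ha16]{Ha16} U. Haagerup, {\it A new look at C$^*$-simplicity and the unique trace property of a group}, in: Operator Algebras and Applications, Abel Symp. 12, Springer, 2016.

\bibitem[HHN22]{HHN22} E. Habbestad, L. Hataishi and S. Neshveyev, {\it Noncommutative Poisson boundaries and Furstenberg--Hamana boundaries of Drinfeld doubles}, J. Math. Pures Appl. 159 (2022); arXiv:2105.03175.

\bibitem[Has07]{Has07} M. B. Hastings, {\it Random unitaries give quantum expanders}, Phys. Rev. A 76 (2007), 032315.

\bibitem[KKSV22]{KKSV22} M. Kalantar, P. Kasprzak, A. Skalski and R. Vergnioux, {\it Noncommutative Furstenberg boundary}, Anal. PDE 15 (2022); arXiv:2002.09657.

\bibitem[KhYo26]{KhYo26} F. Khosravi and S.-G. Youn, {\it Non-unitarizable representations of compact and discrete quantum groups}, arXiv:2608.27737.

\bibitem[Ky08]{Ky08} D. Kyed, {\it $L^2$-Betti numbers of coamenable quantum groups}, M\"unster J. Math. 1 (2008); arXiv:0704.1582.

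\bibitem[LeSaSp16]{LeSaSp16} H. H. Lee, E. Samei and N. Spronk, {\it Similarity degree of Fourier algebras}, J. Funct. Anal. 271 (2016), 593--609; corrigendum, ibid. 277 (2019).

\bibitem[MoOz10]{MoOz10} N. Monod and N. Ozawa, {\it The Dixmier problem, lamplighters and Burnside groups}, J. Funct. Anal. 258 (2010), 255--259.

\bibitem[NeTu13]{NeTu13} S. Neshveyev and L. Tuset, {\it Compact Quantum Groups and Their Representation Categories}, Cours Sp\'ecialis\'es 20, Soc. Math. France, 2013.

\bibitem[NiZu96]{NiZu96} N. Nisan and D. Zuckerman, {\it Randomness is linear in space}, J. Comput. System Sci. 52 (1996), 43--52.

\bibitem[OAI26]{OAI26} OpenAI, {\it Unitarizability implies amenability for discrete groups}, preprint, September 23, 2026, \texttt{github.com/openai/math}.

\bibitem[Pi98]{Pi98} G. Pisier, {\it The similarity degree of an operator algebra}, Algebra i Analiz 10 (1998), 132--186.

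\bibitem[Pi03]{Pi03} G. Pisier, {\it Introduction to Operator Space Theory}, Cambridge Univ. Press, 2003.

\bibitem[Pi07]{Pi07} G. Pisier, {\it Simultaneous similarity, bounded generation and amenability}, Tohoku Math. J. 59 (2007), 79--99.

\bibitem[Pi14]{Pi14} G. Pisier, {\it Quantum expanders and geometry of operator spaces}, J. Eur. Math. Soc. 16 (2014); arXiv:1209.2059.

\bibitem[Ru96]{Ru96} Z.-J. Ruan, {\it Amenability of Hopf von Neumann algebras and Kac algebras}, J. Funct. Anal. 139 (1996), 466--499.

\bibitem[To06]{To06} R. Tomatsu, {\it Amenable discrete quantum groups}, J. Math. Soc. Japan 58 (2006), 949--964.

\end{thebibliography}

\end{document}
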